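\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Pf}{\mathfrak{P}}
\newcommand{\zb}{\mathbf{z}}
\newcommand{\ebf}{\mathbf{e}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\GSpin}{\operatorname{GSpin}}
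\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Kum}{\operatorname{Kum}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\cha}{\operatorname{Char}}

\begin{document}
\title[Kummer Classes and Higher Green Functions]{Kummer Classes and Integrality of Higher Green Functions on Orthogonal Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the value of a principal higher Green function at an arbitrary CM point of an orthogonal Shimura variety by logarithms of algebraic numbers, with no unknown denominator, in every dimension and level. We determine the action of the absolute Galois group of $\Q$ on these numbers and their factorization at every prime. We also obtain congruences between different weights and an extension to special subvarieties of any dimension. The new ingredient is a system of Kummer classes that replaces the Borcherds product, and which is compared with the Green function by a parity argument.
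\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Borcherds showed that the regularized theta lift of a weakly holomorphic modular form of weight $1-n/2$ is the logarithm of the norm of a meromorphic modular form on $\mathrm{O}(n,2)$ \cite{Bor98}. Its CM values are therefore governed by the theory of complex multiplication. In lower weight the lift is a higher Green function, and no modular function lies behind it. We will see that a trace of the Borcherds product survives, namely its classes modulo $M$-th powers, and that these classes control the CM values exactly.

\subsection{CM Values and Their Denominators}
Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$ with $n\ge1$, and $L\subset V$ an even lattice. Let $X_K$ be the Shimura variety for $\GSpin(V)$ and a compact open subgroup $K$ that preserves $\hat L$ and acts trivially on $L^\vee/L$. For $r\ge1$, let
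$$f=\sum_{m,\mu}c(m,\mu)q^m\mathfrak{e}_\mu\in M^!_{1-n/2-2r,L}$$
have rational Fourier coefficients. Its regularized theta lift $\Phi^r_f$ is a \emph{principal higher Green function} on $X_K$ (see section \ref{subsec:Green}). It is smooth outside the union $Z_f$ of the special divisors $Z(m,\mu)$ with $m>0$ and $c(-m,\mu)\ne0$.

Let $E$ be a CM field with maximal real subfield $F$. Suppose that $W\cong E$ is a binary $F$-quadratic space, negative at exactly one real place, and that $\Res_{F/\Q}W$ is embedded in $V$. We use this place to view $F$ inside $\R$. The negative plane $z_0=W\otimes_F\R$ gives a CM point $\zb=[z_0,1]\in X_K(E^{\ab})$. Every CM point has this form after an adelic translation of $L$, $K$ and $f$.

Gross and Zagier conjectured that on $X_0(N)^2$ the value $\Phi^r_f(\zb)$ is an explicit multiple of the logarithm of an algebraic number \cite[section V.4]{GZ86}, \cite[section V.1]{GKZ87}. Building on \cite{Li23}, Bruinier, Li and Yang proved the algebraicity in \cite[Theorem 1.5]{BLY25}. They showed that if $E/\Q$ is biquadratic and $F=\Q(\sqrt D)$, then
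\begin{equation}\label{eq:BLY}
\Phi^r_f(\zb)=\frac1\kappa\left(\log|\alpha_1|+\sqrt D\log|\alpha_2|\right),\qquad \alpha_1,\alpha_2\in E^{\ab},
\end{equation}
compatibly with $\Gal(E^{\ab}/E)$. The integer $\kappa$ depends on the CM point and is not determined.

Our first result removes both the hypothesis on $E$ and the denominator. For a negative plane $z\subset V(\R)$, put
\begin{equation}\label{eq:Pz}
P_z(x):=\sum_{s=0}^r\binom rs\binom{r+n/2-1}{s}Q(x_{z^\perp})^{r-s}(-Q(x_z))^s.
\end{equation}
The polynomial $P_{z_0}$ maps $V$ to $F$. Since the $c(m,\mu)$ have bounded denominators, the group
$$\af:=\big\langle\, c(m,\mu)P_{z_0}(x):\ m\in\Q,\ \mu\in L^\vee/L,\ x\in L+\mu\,\big\rangle_\Z\subset F$$
is finitely generated. Fix a $\Z$-basis $(\lambda_j)$ of $\af$. Let $H\subset E^{\ab}$ be the field of definition of $\zb\in X_K$ over $E$.

\begin{theorem}[Integrality and Reciprocity]\label{thm:main}
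Let $\zb\notin Z_f$ be any CM point. There exist $\alpha_j\in(E^{\ab})^\times$ with $\alpha_j^{24}\in H$ such that
\begin{equation}\label{eq:main}
\Phi^r_f(\sigma\zb)=-4\sum_j\sigma(\lambda_j)\log|\sigma(\alpha_j)|\qquad\text{for all }\sigma\in\Gal(\Qbar/\Q).
\end{equation}
\end{theorem}

Taking $\sigma\in\Gal(\Qbar/E)$ and forgetting the integrality, one recovers \eqref{eq:BLY} and obtains Conjecture 1.6 of \cite{Li23}.

\begin{remark}
The constant $-4$ is the one that occurs for Borcherds products. As an example, take $L=M_2(\Z)$. Then $\Phi^r_f=-2G_{r+1,f}$, where $G_{r+1,f}$ is the classical higher Green function on $X_0(1)^2$, with $\gamma$ and $-\gamma$ counted once. For $r=2$, $f=E_4^2/\Delta$ and $\zb=(i,\frac{1+\sqrt{-23}}2)$, one finds $\af=\frac1{46}\Z$. The theorem then says that $G_{3,f}(\zb)=\frac1{23}\log|\alpha|$. This is exactly the shape of the value computed in \cite[section 1.1]{BEY21}, where $\alpha$ lies in a cubic field and has norm $7^{66}11^{-80}19^{-22}23^{-23}$. In particular it is not a proper power in that field.
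\end{remark}

To factor the $\alpha_j$, embed $L$ primitively into an even unimodular lattice $L^\diamond$ of signature $(n^\diamond,2)$, with orthogonal complement $\Lambda$. This is always possible \cite{Nik79}. Let $\Pf$ be a place of $\Qbar$ above a prime $p$. The Kuga-Satake variety attached to $\zb$ and $L^\diamond$ has good reduction at $\Pf$, and the special endomorphisms of the reduction span a positive definite $\Z_{(p)}$-lattice $N\supset\Lambda_{(p)}$. A class $y\in N/\Lambda_{(p)}$ determines a Fourier coefficient $c(y)$ of $f$, a value $P_{z_0}(y)\in F$, and the valuation $i(y)$ of the obstruction to lifting $y$ to characteristic zero (see section \ref{subsec:factor}).

\begin{theorem}[Factorization]\label{thm:factor}
The numbers in Theorem \ref{thm:main} can be chosen such that, at every finite place $\Pf$,
$$\sum_j\lambda_j\ord_\Pf(\alpha_j)=\frac12\sum_{y}c(y)P_{z_0}(y)\,i(y).$$
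The sum runs over the finitely many $y\in N/\Lambda_{(p)}$ with $c(y)P_{z_0}(y)\neq0$.
\end{theorem}

There is no condition on $L$, $K$ or $E$ at $p$. As the $\lambda_j$ are linearly independent over $\Q$, the formula determines each $\ord_\Pf(\alpha_j)$.

Both theorems come from a statement in which the point need not be CM and several weights may be mixed. To a form $f$ of weight $1-n/2-k$ and a harmonic polynomial $P$ of degree $k\ge1$ on $V$, we attach a Green function $\Phi_f(z,h,P)$, such that $\Phi^r_f(z,h)=\Phi_f(z,h,P_z)$. We also replace $W$ by an $F$-quadratic space $U$ of any dimension, with Shimura variety $S_U$ at infinite level (see section \ref{subsec:Sh}).

\begin{theorem}[Special Subvarieties and Congruences]\label{thm:sub}
Let $U\subset V$ be an admissible subspace. Let $(f_i,P_i)$ be finitely many pairs as above, with rational coefficients, such that $P_i$ is $\SO(U)$-invariant and $S_U$ does not map into $Z_{f_i}$. Suppose that
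\begin{equation}\label{eq:int}
\sum_ic_i(m,\mu)P_i(x)\in\Z\qquad\text{for all }m\in\Q,\ \mu\in L^\vee/L,\ x\in L+\mu.
\end{equation}
Then there is a rational function $\Psi$ on the canonical model $S_U$ such that
$$\sum_i\Phi_{f_i}(z,h,P_i)=-4\log|\Psi(z,h)|\qquad\text{on }S_U(\Cb).$$
\end{theorem}

By Zarhin's description of Hodge groups \cite{Zar83}, every rational $P$ that is a Hodge class at a point $z$ is $\SO(U)$-invariant for some admissible $U$ whose domain contains $z$. So the theorem covers every Hodge class of this kind at every algebraic point outside $Z_f$. Mixing weights gives congruences already on the product of two modular curves.

\begin{corollary}\label{cor:cong}
Let $p\ge5$ be a prime, $p^j\mid r$ with $j\ge1$, and $r'=r/p$. Let $f\in M^!_{-2r}$ and $A\in M_{p-1}$ have level one and integer coefficients, with $A\equiv1\bmod p$, and put $f'=fA^{2r'}$. If $z_1,z_2$ are CM points of discriminants $d_1,d_2$ and $(z_1,z_2)\notin Z_f\cup Z_{f'}$, then
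$$(d_1d_2)^{r/2}G_{r+1,f}(z_1,z_2)-(d_1d_2)^{r'/2}G_{r'+1,f'}(z_1,z_2)=2p^j\log|\alpha|$$
for some $\alpha\in\Q(\sqrt{d_1},\sqrt{d_2})^{\ab}$.
\end{corollary}

\subsection{Comparison to Previous Works}
For $F=\Q$, algebraicity was proved by Viazovska \cite{Via11} and by Bruinier, Ehlen and Yang \cite{BEY21}. The conjecture of Gross and Zagier has no denominator in its original form (see \cite[Conjecture 1.1]{BEY21}), and Viazovska established that form for equal prime discriminants \cite{Via19}. For general $F$, Li treated the difference of two values in a CM cycle \cite[Theorem 1.3]{Li23}. He used Bruinier's lift over totally real fields \cite{Bru12}, which is the logarithm of a rational function up to an unknown constant. The average over the cycle was computed and factored for biquadratic $E$ in \cite[Theorem 1.2]{BLY25}, by a method based on the Doi-Naganuma lift. M.~Zhang has recently applied that method to twisted averages for non-Galois quartic fields \cite{Zha26}. Our proofs do not use these results. They work for all $E$ at once, and they concern single points rather than averages.

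There is also a motivic approach, due to S.~Zhang \cite{Zha97} and Mellit \cite{Mel08}, and developed by Brown and Fonseca \cite{BF25} and by Doran and Kerr \cite{DK25}. There the value is a period of an extension that is expected to be a Kummer extension. In general this expectation rests on open conjectures about algebraic cycles. Theorem \ref{thm:compare} below proves unconditionally that the real and the \'etale realization come from one algebraic number. We construct no cycles. The formula in Theorem \ref{thm:factor} has the shape of the local heights in \cite{Zha97}.

\subsection{Proof Strategy}
The function $\Phi_f(z,1,P)$ has logarithmic singularities along a divisor whose multiplicities involve the values $P(x)$. This divisor is not invariant under any arithmetic group, but its reduction modulo $\Z$ is. Using a theorem of Funke and Millson, we show that the reduction is the divisor of a canonical class
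$$\chi_P\in\Fc_V^\times\otimes\Q/\Z,$$
where $\Fc_V$ is the field of arithmetic modular functions of all levels. This is in the spirit of Soul\'e's twisting of units \cite{Sou81}. Under \eqref{eq:int} the divisor vanishes. The congruence subgroup property then makes the class constant, and a Fourier expansion shows that it is trivial.

The main step is to find one algebraic number that gives both $\Phi_f(\zb,P)$ and $\chi_P(\zb)$. As in \cite{Via11,Li23}, we use the embedding trick of \cite[section 8]{Bor98}, and as in \cite{Li23} we pass to Shimura varieties over $F$. On a large subvariety where $P$ remains a Hodge class, the failure of the comparison is a constant, much as in Deligne's Principle B \cite{Del82}. This is the unknown constant mentioned above. To determine it, we arrange that $V$ is an $F$-space and that $P=\pi(u)$ is an \emph{odd} polynomial function of a vector $u\in V$. The constant $b(u)$ attached to the subvariety $u^\perp$ turns out to be a polynomial in $u$. It is invariant under an arithmetic group, hence even. Being also odd, it vanishes.

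For the factorization we compute the divisor of $\chi_P$ on a smooth integral model, as Howard and Madapusi Pera did for Borcherds products \cite{HMP20}. Here vertical components are excluded because $P$ varies in a representation without invariant linear forms.

\subsection{Outlook and Organization}
Two points are left open. We do not claim that the exponent $24$ is optimal for a given lattice. We also do not evaluate the multiplicities $i(y)$ in closed form; for big CM points at good primes, such lengths are computed in \cite[section 7]{AGHMP18}. Thus Theorem \ref{thm:factor} complements, but does not reprove, the formula in terms of Whittaker functions in \cite[Theorem 1.2]{BLY25}.

Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:Kummer} constructs the classes $\chi_P$ and proves their integrality. Section \ref{sec:compare} compares them with the Green functions, and section \ref{sec:proofs} deduces the results above.

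\section{Preliminaries}\label{sec:prelim}
We write $\hat\Q$ for the finite adeles, $\hat V=V\otimes\hat\Q$ and $\ebf(\tau)=e^{2\pi i\tau}$, and we view $\Qbar$ inside $\Cb$. For a field $\Fc$ of characteristic zero, put
$$\Fc^\times_\Q:=\Fc^\times\otimes\Q,\qquad \Kum(\Fc):=\Fc^\times\otimes\Q/\Z=H^1(\Fc,\mu_\infty).$$
Both groups are written multiplicatively. The image $[\psi]\in\Kum(\Fc)$ of $\psi\in\Fc^\times_\Q$ is trivial if and only if $\psi$ comes from $\Fc^\times$.

\begin{lemma}\label{lemma:unique}
For a number field $E$, an element $\alpha\in(E^{\ab})^\times_\Q$ is determined by the classes $[\alpha^a]$ with $a\in\Q$.
\end{lemma}
\begin{proof}
Suppose all these classes are trivial. Then $\alpha$ is represented by an element $\beta$ of a finite extension $E'\subset E^{\ab}$ of $E$, and all roots of $\beta$ lie in $E^{\ab}$. If $\ell$ is a prime with $\mu_\ell\not\subset E'$, this forces $\beta$ to be an $\ell$-th power in $E'$. That happens for all large $\ell$, so $\beta$ is a root of unity.
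\end{proof}

\subsection{Shimura Varieties and Special Divisors}\label{subsec:Sh}
We refer to \cite{Del79,Kud97} for the following facts. An \emph{admissible subspace} of $V$ is a quadratic space $(U,Q_U)$ over a totally real field $F\subset\R$, with an isometric embedding of $(U,\tr_{F/\Q}Q_U)$ into $V$, such that $U\otimes_F\R$ has signature $(n_U,2)$. Then $U$ is positive definite at the other real places, and $U^\perp\subset V$ is positive definite. The space $V$ itself is admissible, with $F=\Q$.

Put $G_U=\Res_{F/\Q}\GSpin(U)$. It maps to $G_V$ and acts trivially on $U^\perp$. For $n_U\ge1$, let $\Db_U=\Db_U^+\sqcup\Db_U^-$ be the domain of oriented negative planes in $U\otimes_F\R$. Let $S_U$ be the limit over all levels of the canonical models for $(G_U,\Db_U)$ over $F$. It is an integral scheme, and its function field $\Fc_U$ has field of constants $F^{\ab}$. Over $F^{\ab}$ it is the tower of the varieties $\Gamma\backslash\Db^+_U$, for the congruence subgroups $\Gamma\subset\Spin(U)(F)$.

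If $n_U=0$, then $U=W$ is as in the introduction and $G_W=\Res_{E/\Q}\mathbb{G}_m$. We choose an orientation, put $\Db_W=\{z_0\}$, and view $E\subset\Cb$ as the reflex field. The canonical model $S_W$ over $E$ is the spectrum of $\Fc_W=E^{\ab}$.

In both cases we regard $\psi\in\Fc_U$ as a function on $\Db_U\times G_U(\hat\Q)$, and $G_U(\hat\Q)$ acts by $(g\psi)(z,h)=\psi(z,hg)$. An inclusion $U'\subset U$ of admissible $F$-spaces gives morphisms $S_{U'}\to S_U\to S_V$. We write $\eta_U\in S_V$ for the image of the generic point of $S_U$.

For $x\ne0$ let $\Db_x=\{z:z\perp x\}$. For $m\in F$ totally positive and a $\Q$-valued Schwartz function $\varphi$ on $\hat U$, the special divisor $Z(m,\varphi)$ on $S_U$ is defined over $F$. On $\Db_U\times\{h\}$ it equals $\sum_{Q_U(x)=m}\varphi(h^{-1}x)\Db_x$. We also allow $\varphi$ with values in $\Q/\Z$.

An element of $(\Fc_U)^\times_\Q$ or $\Kum(\Fc_U)$ has a divisor, with coefficients in $\Q$ or $\Q/\Z$. We call the element \emph{regular} at a point if no component of its divisor passes through that point. Since the local rings at neat level are factorial, it is then given by a root of a local unit, and can be specialized to the residue field. In particular, elements on $S_V$ that are regular at $\eta_U$ can be restricted to $S_U$.

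\subsection{Arithmetic Spin Groups}\label{subsec:spin}
Let $U$ be admissible with $\dim_FU\ge8$, and $\Gamma\subset\Spin(U)(F)$ an arithmetic group. It is finitely generated, and Zariski dense in $\Res_{F/\Q}\Spin(U)$ by Borel's density theorem. We need two deeper facts.
\begin{enumerate}
\item[(A)] $H^1(\Gamma,\rho)=0$ for every finite dimensional representation $\rho$ in characteristic zero \cite[section IX.5]{Mar91}. In particular $\Gamma$ has finite abelianization.
\item[(B)] Every subgroup of finite index in $\Gamma$ is a congruence subgroup. Indeed, the congruence kernel is central \cite{Kne79}, and hence dual to the metaplectic kernel. The latter is trivial by the main theorem of \cite{PR96}, because the real Lie group $\Spin(n_U,2)$ is not simply connected.
\end{enumerate}

\begin{lemma}\label{lemma:const}
Let $\dim_FU\ge8$, and let $F^{\ab}\subset\Bbbk\subset\Qbar$ be a field. An element of $\Kum(\Bbbk\Fc_U)$ with trivial divisor lies in $\Kum(\Bbbk)$.
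\end{lemma}
\begin{proof}
Write the element as $\psi\otimes\frac1M$. Then $M$ divides $\dv\psi$, so $\psi^{1/M}$ defines an \'etale $\mu_M$-torsor over the model over $\Bbbk$ of some neat quotient $\Gamma\backslash\Db^+_U$. By (B) it becomes trivial over $\Cb$ after passing to a congruence subgroup. It is then pulled back from $\Bbbk$.
\end{proof}

\subsection{Green Functions with Harmonic Coefficients}\label{subsec:Green}
Fix $k\ge1$. Let $\Hc=\Hc_k(V)$ be the space of rational harmonic polynomials on $V$ that are homogeneous of degree $k$. It is a non-trivial, absolutely irreducible representation of $\Spin(V)$. Let $f$ be weakly holomorphic of weight $1-n/2-k$ for the dual of the Weil representation $\rho_L$, with rational coefficients. For $x\in\hat V$, put $c(m,x)=c(m,\mu)$ if $x\in\hat L+\mu$, and $c(m,x)=0$ if $x\notin\hat L^\vee$. The weight forces $c(m,-x)=(-1)^kc(m,x)$. For $h\in G_V(\hat\Q)$, let $hf$ be the form for $hL$ with coefficients $c(m,h^{-1}x)$. For $x\in V$ we abbreviate
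$$c_h(x):=c(-Q(x),h^{-1}x),\qquad c(x):=c(-Q(x),x).$$

For $P\in\Hc\otimes\R$, $z\in\Db_V$ and $\tau=u+iv$, define
$$\varphi(x,\tau,z,P):=v\,\big(e^{-\Delta/8\pi v}(P|_{z^\perp})\big)(x_{z^\perp})\,\ebf\big(Q(x_{z^\perp})\tau+Q(x_z)\bar\tau\big),$$
where $\Delta$ is the Laplacian of $z^\perp$. Summing over the cosets $h(L+\mu)$ gives a theta function $\Theta(\tau,z,h,P)$ of weight $n/2-1+k$ for $\rho_L$ \cite[Theorem 4.1]{Bor98}. With the regularization of \cite[section 6]{Bor98}, put
$$\Phi_f(z,h,P):=\int^{\mathrm{reg}}\langle f(\tau),\Theta(\tau,z,h,P)\rangle\frac{du\,dv}{v^2}.$$
This is defined for every $z$ and linear in $P$. For $\gamma\in G_V(\Q)$ it satisfies
\begin{equation}\label{eq:Phiinv}
\Phi_f(\gamma z,\gamma h,\gamma P)=\Phi_f(z,h,P)=\Phi_{hf}(z,1,P).
\end{equation}

Let $R=2i\partial_\tau+w/v$ in weight $w$ and $\mathsf L=-2iv^2\partial_{\bar\tau}$ be the Maass operators. Applying $-R/4\pi$ to $\varphi$ has the effect of multiplying $P|_{z^\perp}$ by $Q$. The polynomial $P_z$ in \eqref{eq:Pz} is harmonic and restricts to $Q^r$ on $z^\perp$. So $\Theta(\tau,z,h,P_z)$ is the image of the Siegel theta function under $(-R/4\pi)^r$. By the integral representation of the higher Green function \cite[section 2.4]{BLY25}, we obtain
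\begin{equation}\label{eq:zonal}
\Phi^r_f(z,h)=\Phi_f(z,h,P_z).
\end{equation}

\begin{lemma}\label{lemma:sing}
Let $z_1\in\Db_V$, and let $\gamma_0$ be Euler's constant. The function
$$\Phi_f(z,h,P)+\sum_{0\ne x\in V,\ x\perp z_1}c_h(x)P(x)\log\big(4\pi e^{\gamma_0}|Q(x_z)|\big)$$
extends continuously from the complement of the $\Db_x$ with $c_h(x)\neq0$ to a neighborhood of $z_1$. The extension has the value $\Phi_f(z_1,h,P)$ at $z_1$.
\end{lemma}
\begin{proof}
Up to a smooth function, $\Phi_f$ is the constant term at $s=0$ of
$$\sum_{x\in V}c_h(x)\sum_{j\ge0}p_j(x,z)\int_1^\infty e^{4\pi Q(x_z)v}v^{-1-j-s}dv,$$
where the $p_j$ are smooth in $z$ and $p_0=P(x_{z^\perp})$. The $x$ not orthogonal to $z_1$ contribute a smooth function near $z_1$, and only finitely many $x$ remain. Their terms with $j\ge1$ are continuous. For $j=0$ the integral contributes $0$ if $x_z=0$, and $-\log(4\pi e^{\gamma_0}|Q(x_z)|)+O(|Q(x_z)|)$ otherwise. Since $P(x_{z^\perp})-P(x)=O(|Q(x_z)|^{1/2})$, the claim follows.
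\end{proof}

Represent $z$ by an isotropic vector $Z\in V(\Cb)$ depending holomorphically on $z$. Then $|Q(x_z)|=|(x,Z)|^2/|(Z,\bar Z)|$. Put $\Omega=-dd^c\log|(Z,\bar Z)|$.

\begin{lemma}\label{lemma:curv}
Let $U$ be admissible with $n_U\ge1$, let $P\in\Hc$ be $G_U$-invariant, and $h\in G_U(\hat\Q)$. On $\Db_U$, away from the $\Db_x$ with $x\notin U^\perp$ and $c_h(x)\ne0$, we have
$$dd^c\,\Phi_f(z,h,P)=e\,\Omega,\qquad e:=\sum_{x\in U^\perp}c(x)P(x).$$
\end{lemma}
\begin{proof}
Write $V(\R)=V_1\oplus V_2$ with $V_1=U\otimes_F\R$. As $P$ is $\SO(V_1)$-invariant, it is a sum of real harmonic polynomials $A(Q(x_1),Q(x_2))B(x_2)$, with $A$ and $B$ homogeneous and $B$ harmonic. We treat one such term. Its harmonicity means
\begin{equation}\label{eq:harm}
(X\partial_X^2+w_1\partial_X+Y\partial_Y^2+w_2\partial_Y)A(X,Y)=0,
\end{equation}
where $w_1=\frac12\dim V_1$ and $w_2=\frac12\dim V_2+\deg B$. Let $\varphi_0(x_1,\tau_1,z)$ be the Gaussian of $V_1$, and $\varphi_2=B(x_2)\ebf(Q(x_2)\tau_2)$. With $\mathcal A=A(-R_1/4\pi,-R_2/4\pi)$, we have $\varphi=\mathcal A(\varphi_0\varphi_2)|_{\tau_1=\tau_2}$ for $z\in\Db_U$.

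The Kudla-Millson form $\varphi_{KM}$ of $V_1$ has weight $w_1$, and satisfies $dd^c\varphi_0=-\mathsf L_1\varphi_{KM}$ and $\varphi_{KM}(0)=-\Omega$ (see \cite[Theorem 4.4]{BF04} and \cite[section 3.1]{Bru12}). In weight $w$ we have $\mathsf LR^a=R^a\mathsf L-a(w+a-1)R^{a-1}$. So by \eqref{eq:harm}, $\mathcal A$ commutes with $\mathsf L_1+\mathsf L_2$ on functions of weight $(w_1,w_2)$. Since $\mathsf L_2\varphi_2=0$, this gives
$$dd^c\varphi=-\mathsf L\varphi',\qquad\varphi':=\mathcal A(\varphi_{KM}\varphi_2)|_{\tau_1=\tau_2}.$$
The theta function $\Theta'$ of $\varphi'$ has weight $n/2+1+k$. The terms of $\Theta$ with $x\in U^\perp$ do not depend on $z\in\Db_U$, and the other terms of the integrand decay exponentially after integration over $u$. We may therefore differentiate under the integral, and Stokes' theorem yields
$$dd^c\Phi_f=-\lim_{v\to\infty}\int_0^1\langle f,\Theta'\rangle(u+iv)\,du.$$
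Only the $x\in U^\perp$ survive in the limit. Each contributes $-c(x)A(0,Q(x))B(x)\Omega$ to the integral, which proves the lemma.
\end{proof}

\subsection{Lifting to Larger Spaces}
Let $V'$ be a positive definite rational quadratic space, and let $P'$ be the constant $1$ or a rational linear form on $V'$. Let $\tilde f$ be a weakly holomorphic form with rational coefficients $\tilde c$, for a lattice in $V\oplus V'$ and the degree $k+\deg P'$. We call $\tilde f$ a \emph{lift} of $f$ if
\begin{equation}\label{eq:lift}
c(m,x)=\sum_{x'\in V'}\tilde c(m-Q(x'),x+x')P'(x')\qquad\text{for all }m\in\Q,\ x\in\hat V.
\end{equation}
For $z\in\Db_V$ and $h\in G_V(\hat\Q)$ the two theta integrals then have the same integrand, so
\begin{equation}\label{eq:pull}
\Phi_{\tilde f}(z,h,PP')=\Phi_f(z,h,P).
\end{equation}

\begin{lemma}\label{lemma:lift}
\begin{enumerate}
\item For $V'=\Q^5$ with the form $12\sum x_i^2$ and $P'=1$, there is a weakly holomorphic form $g$ with integer coefficients such that $f\otimes g$ is a lift of $f$, for all $V$ and $f$. We call it the \emph{standard lift}.
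\item For every $V'$ there is a lift with $P'=1$. If $V'$ represents $2$, there is also a lift with $\deg P'=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use theta quotients as in \cite{Gri99}. Let $\vartheta(\tau,w)$ be the odd Jacobi theta function. By the triple product formula,
$$\phi:=\frac{\vartheta(\tau,5w)}{\vartheta(\tau,w)}-\frac{\vartheta(\tau,4w)^2}{\vartheta(\tau,2w)^2}$$
is a weak Jacobi form of weight $0$ and index $12$ with integer coefficients, and $\phi(\tau,0)=5-4=1$. The theta decomposition of $\phi^m$ gives a weakly holomorphic form of weight $-1/2$ for the lattice $(\Z,12mx^2)$. It has integer coefficients and pairs with the theta series of this lattice to $1$. Every $V'$ is spanned by an orthogonal sum of such lattices, so tensor products prove the claims with $P'=1$.

Similarly, $\vartheta(\tau,2w)/\eta(\tau)^3$ has weight $-1$ and index $2$, and its $w$-derivative at $0$ is a non-zero constant. This gives a form of weight $-3/2$ for $(\Z,2x^2)$ that pairs to $1$ with the theta series of a rational linear form $P'$. Use it on one line of $V'$, and the previous forms on the complement.
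\end{proof}

\section{Kummer Classes}\label{sec:Kummer}
In this section we construct the classes $\chi_P$, and show that they are trivial under the condition \eqref{eq:int}.

\subsection{Construction}
For $P\in\Hc\otimes\hat\Q$, the function $\varphi_{m,P}(x)=\frac12c(-m,x)P(x)\in\hat\Q/\hat\Z=\Q/\Z$ is a Schwartz function on $\hat V$. Put
$$\bar D_P:=\sum_{m>0}Z(m,\varphi_{m,P}).$$
If $P\in\Hc$ and $hP=P$, then on $\Db_V\times\{h\}$ this is the reduction modulo $\Z$ of
\begin{equation}\label{eq:DP}
D_{P,h}:=\frac12\sum_{x\in V,\ Q(x)>0}c_h(x)P(x)\,\Db_x.
\end{equation}
Every homomorphism from $\Hc$ to a torsion group kills a lattice, and so extends continuously to $\Hc\otimes\hat\Q$. We use this extension without comment.

\begin{proposition}\label{prop:Kummer}
To every $V$ and $f$ one can attach a homomorphism $\chi^f:\Hc\to\Kum(\Fc_V)$, $P\mapsto\chi^f_P$, such that
\begin{enumerate}
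\item $\dv\chi^f_P=\bar D_P$,
\item $\chi^{hf}_{hP}=h\chi^f_P$ for all $h\in G_V(\hat\Q)$ and $P\in\Hc\otimes\hat\Q$,
\item for every lift $\tilde f$ of $f$, the class $\chi^{\tilde f}_{PP'}$ is regular at $\eta_V$ and restricts to $\chi^f_P$.
\end{enumerate}
\end{proposition}
\begin{proof}
Call a homomorphism a \emph{Kummer system} if it satisfies (1) and is equivariant for some open subgroup of $\Spin(V)(\hat\Q)$. In the first two steps we assume $\dim V\ge8$. Let $\Gamma\subset\Spin(V)(\Q)$ be a neat congruence subgroup fixing all cosets $L+\mu$, and $Y=\Gamma\backslash\Db_V^+$.

\emph{Step 1: each $\bar D_P$ is the divisor of an element of $\Kum(\Fc_V)$.} Let $\mathrm{ev}_x\in\Hc^\vee$ be evaluation at $x$. The cycles $\sum_{x\in L+\mu,\,Q(x)=m}\Db_x\otimes\mathrm{ev}_x$ have classes in $H^2(Y,\Hc^\vee)$. By \cite[Theorem 1.1]{FM06}, these classes are the Fourier coefficients of a holomorphic cusp form of weight $n/2+1+k$. It is the cohomology class of a theta series, so it transforms with $\rho_L$. Its pairing with $f$ is weakly holomorphic of weight $2$ and level one, and so has constant term zero. Thus $\frac12\sum_xc(x)\Db_x\otimes\mathrm{ev}_x$ has class zero in $H^2(Y,\Hc^\vee)$.

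Since $Y$ has finite homotopy type, the class vanishes in $H^2(Y,\Xi)$ for a large enough $\Gamma$-stable lattice $\Xi\subset\Hc^\vee$. Evaluation at $P\in\Hc$ gives a map $\Xi\to\frac1M\Z/\Z$ for some $M$, which is invariant under a congruence subgroup. On the corresponding cover $Y'$, the class of $\bar D_P$ in $H^2(Y',\frac1M\Z/\Z)$ is therefore zero. By the Kummer sequence, $\mathrm{Pic}(Y'_{\Qbar})/M$ injects into this group. Hence $\bar D_P$ is the divisor of an element of $\Kum(\Qbar\Fc_V)$. This element is unique by Lemma \ref{lemma:const}, and so is fixed by $\Gal(\Qbar/\Q^{\ab})$. The obstruction to descending it to $\Kum(\Fc_V)$ lies in $H^2(\Q^{\ab},\mu_\infty)=\mathrm{Br}(\Q^{\ab})=0$.

\emph{Step 2: there is exactly one Kummer system.} By Step 1 and Lemma \ref{lemma:const}, the pairs $(P,\chi)$ with $\dv\chi=\bar D_P$ form an extension of the $\Gamma$-module $\Hc$ by the trivial module $C=\Kum(\Q^{\ab})$. As $C$ is divisible, it splits as an extension of groups. The obstruction to an equivariant splitting lies in $H^1(\Gamma,\Hom(\Hc,C))$, and two such splittings differ by an element of $H^0(\Gamma,\Hom(\Hc,C))$. Now $\Hom(\Hc,C)=\Hc^\vee\otimes_\Q\Hom(\Q,C)$ is a direct sum of copies of $\Hc^\vee$, and $\Gamma$ is finitely generated. So both groups vanish, by (A) and Zariski density. By strong approximation and continuity, the unique splitting is equivariant for an open subgroup of $\Spin(V)(\hat\Q)$.

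Property (2) follows in this case, because $P\mapsto h\chi^f_{h^{-1}P}$ is a Kummer system for $hf$.

\emph{Step 3: restriction.} Let $V$ be arbitrary, and let $\tilde\chi$ be a Kummer system for a lift of $f$. The branches of special divisors through $\eta_V$ are the $\Db_{x'}$ with $x'\in V'$. They do not occur in $\bar D_{PP'}$, because $P(0)=0$. So $\tilde\chi_{PP'}$ is regular at $\eta_V$. Since $\Db_{x+x'}\cap\Db_V=\Db_x$, equation \eqref{eq:lift} shows that its restriction has divisor $\bar D_P$. Thus Kummer systems restrict to Kummer systems.

Define $\chi^f$ to be the restriction of the Kummer system of the standard lift $f\otimes g$. It satisfies (1) and (2). If $\tilde f$ is any lift of $f$, then $\tilde f\otimes g$ is a lift of $f\otimes g$. By Step 2, the Kummer system of the former restricts to that of the latter. Restricting further to $S_V$ gives (3).
\end{proof}

\subsection{Integrality}
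\begin{proposition}\label{prop:integral}
If the pairs $(f_i,P_i)$ satisfy \eqref{eq:int}, then $\prod_i\chi^{f_i}_{P_i}=1$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:Kummer}(3), it suffices to prove this for the standard lifts $\tilde f_i$ on $\tilde V=V\oplus V'$. They still satisfy \eqref{eq:int}, since $g$ has integer coefficients. The vectors $x$ and $-x$ contribute equally to \eqref{eq:DP}, so $\chi:=\prod_i\chi^{\tilde f_i}_{P_i}$ has trivial divisor. By Lemma \ref{lemma:const} it lies in $\Kum(\Q^{\ab})$.

Let $K^1\subset\Spin(\tilde V)(\hat\Q)$ be a compact open subgroup fixing all $\tilde f_i$. We claim that there are an isotropic vector $0\ne e\in\tilde V$ and $h\in K^1$ with $he\in\hat V'$. As $\dim V'=5$, there is an isotropic $\hat e\in\hat V'$ that is non-zero at all primes and primitive at almost all of them. The group $\Spin(\tilde V)(\hat\Q)$ acts transitively on the adelic isotropic vectors of $\tilde V$ with these properties. Among them are rational vectors, by Meyer's theorem. Since $\Spin(\tilde V)(\hat\Q)=K^1\Spin(\tilde V)(\Q)$, the claim follows.

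Use the tube domain coordinates attached to $e$. By the $q$-expansion principle \cite[section 4]{HMP20}, every element of $\Fc_{\tilde V}$ is, on $\Db^+_{\tilde V}\times\{1\}$, a quotient of two holomorphic modular forms with Fourier coefficients in $\Q^{\ab}$. Order the exponents by a real linear form that is positive on the closed cone of exponents and injective on rational vectors. Taking leading coefficients then gives a homomorphism
$$\lc:\Kum(\Fc_{\tilde V})\to\Kum(\Q^{\ab}),$$
which is the identity on constants. Let $N_e$ be the unipotent radical of the stabilizer of $e$. Its rational points act by translations, which multiply Fourier coefficients by roots of unity. So they do not change $\lc$.

Consequently $P\mapsto\lc(\chi^{\tilde f_i}_P)$ factors through the coinvariants of $N_e(\Q)\cap K^1$, which are those of $N_e$. By highest weight theory, $\mathrm{ev}_e$ spans the $N_e$-invariants in the dual of the space of harmonic polynomials. Hence $\lc(\chi^{\tilde f_i}_P)=1$ whenever $P(e)=0$, and by continuity this holds for adelic $P$ as well. Now $(h^{-1}P_i)(e)=P_i(he)=0$, because $P_i$ vanishes on $V'$. Since $h$ fixes constants,
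$$\chi=\lc(h^{-1}\chi)=\prod_i\lc\big(\chi^{\tilde f_i}_{h^{-1}P_i}\big)=1.$$
This finishes the proof.
\end{proof}

\section{Comparison with the Green Function}\label{sec:compare}
We fix $f$ and write $\chi=\chi^f$. The goal of this section is Theorem \ref{thm:compare}. It says that, on a subvariety where $P$ is invariant, $\Phi_f(\cdot,P)$ and $\chi_P$ come from one rational function. After lifting, the subvariety may lie inside the singular divisor, so we allow this from the start.

\subsection{The Defect}
Let $U$ be admissible. A \emph{pair} on $S_U$ consists of a homomorphism $\xi:\Q\to\Kum(\Fc_U)$ and a real function $\phi$ on $\Db_U\times G_U(\hat\Q)$. We require $\phi$ to be right invariant under an open subgroup, and defined and continuous on a dense open set. Functions that agree on such a set are identified. Pairs $(\phi,\xi)$ form a $\Q$-vector space. Let $\Bc(U)$ be its quotient by the pairs
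$$\rho(\psi):=\big(-4\log|\psi|,\ a\mapsto[\psi^a]\big),\qquad\psi\in(\Fc_U)^\times_\Q.$$

For $n_U\ge1$, call a pair \emph{constant} if $\xi$ has values in $\Kum(F^{\ab})$ and $\phi$ is a function on $\pi_0(S_U(\Cb))=\Gal(F^{\ab}/F)$. Let $\Bc_F$ be the space of constant pairs modulo $\rho((F^{\ab})^\times_\Q)$. It does not depend on $U$. It injects into $\Bc(U)$, since $\psi$ is constant whenever $|\psi|$ is locally constant. For $n_U=0$ we still have a natural map $\Bc_F\to\Bc(U)$.

Let $P\in\Hc$ be $G_U$-invariant. Only finitely many $x\in U^\perp$ have $c(x)\ne0$. So we can choose $\Q$-valued Schwartz functions $\varphi_m$ on $\hat V$, almost all zero, with $\varphi_{Q(x)}(x)=\frac12c(x)P(x)$ for all $0\ne x\in U^\perp$. For every $h\in G_U(\hat\Q)$, the divisor
\begin{equation}\label{eq:Z}
D^\circ:=\sum_{m>0}Z(m,\varphi_m)
\end{equation}
agrees with $D_{P,h}$ near a general point of $\Db_U\times\{h\}$. A \emph{local equation} for $(P,U)$ is an element $t\in(\Fc_V)^\times_\Q$ whose divisor equals $D^\circ$ near $\eta_U$. It exists, and is unique up to elements regular at $\eta_U$. If $S_U$ does not map into $Z_f$, we may take $t=1$.

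For $a\in\Q$, the class $\chi_{aP}[t^{-a}]$ is regular at $\eta_U$. By Lemma \ref{lemma:sing}, the function $\Phi_f(\cdot,P)+4\log|t|$ extends continuously to the general points of $\Db_U\times\{h\}$. We define the \emph{defect}
\begin{equation}\label{eq:defect}
\delta_U(P):=\Big(\big(\Phi_f(\cdot,P)+4\log|t|\big)\big|_{S_U},\ a\mapsto\big(\chi_{aP}[t^{-a}]\big)\big|_{S_U}\Big)\in\Bc(U).
\end{equation}
It is independent of $t$, and $\Q$-linear in $P$.

\begin{lemma}\label{lemma:restrict}
\begin{enumerate}
\item Let $U'\subset U$ be admissible $F$-spaces with $n_U\ge1$. If $\delta_U(P)=b\in\Bc_F$, then $\delta_{U'}(P)$ is the image of $b$.
\item The defect of $(P,U)$ for $f$ equals the defect of $(PP',U)$ for any lift of $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A local equation for $(P,U')$ is also one for $(P,U)$, as $\eta_{U'}$ is a specialization of $\eta_U$. With this choice, the pair \eqref{eq:defect} on $S_U$ restricts to the pair defining $\delta_{U'}(P)$. By assumption it is the sum of a constant pair and some $\rho(\psi)$. Then $\log|\psi|$ is bounded near a general point of $\Db_{U'}$. So $\psi$ is regular there and can be restricted too.

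(2) Let $\tilde t$ be a local equation for $(PP',U)$. It is regular at $\eta_V$, because $PP'$ vanishes on $V'$. By \eqref{eq:lift} it restricts to a local equation for $(P,U)$. For the same reason, Lemma \ref{lemma:sing} shows that at a general point of $\Db_V$ the value of $\Phi_{\tilde f}(\cdot,PP')$ equals its limit. Now apply \eqref{eq:pull} and Proposition \ref{prop:Kummer}(3).
\end{proof}

\subsection{Constancy of the Defect}
\begin{proposition}\label{prop:constant}
If $\dim_FU\ge8$, then $\delta_U(P)\in\Bc_F$.
\end{proposition}
\begin{proof}
Let $(\phi,\xi)$ be the pair \eqref{eq:defect}, and put $t^\circ=t\prod_{0\ne x\in U^\perp}(x,Z)^{-c(x)P(x)/2}$. By Lemma \ref{lemma:sing}, on a dense open subset of $\Db_U\times\{h\}$ we have
$$\phi=\Phi_f(z,h,P)+4\log|t^\circ|+e\log|(Z,\bar Z)|+\text{const},$$
with $e$ as in Lemma \ref{lemma:curv}. That lemma shows that $\phi$ is pluriharmonic there.

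Let $D$ be the restriction of $D_{P,h}-\dv t$ to $\Db_U\times\{h\}$, for varying $h\in G_U(\hat\Q)$. By Lemma \ref{lemma:sing}, the function $\phi$ is locally $-4\log|\text{equation of }D|$ plus a continuous function. We check that $D$ is a $\Q$-divisor on $S_U$, defined over $F$. This is clear for the restriction of $D^\circ-\dv t$, with $D^\circ$ as in \eqref{eq:Z}. For $D_{P,h}-D^\circ$, write $x=u+x'$ with $u\in U$ and $x'\in U^\perp$. The terms with $u=0$ cancel. For the others, $\Db_x\cap\Db_U=\Db_u$ is empty unless $Q_U(u)$ is totally positive, so only finitely many pairs $(Q_U(u),x')$ occur. Since $P(x)$ depends only on this pair, we obtain a rational combination of special divisors of $S_U$.

Choose $M$ such that $MD$ is integral. As $\Db_U^\pm$ is simply connected, on each component we have $M\phi=-4\log|\Psi'|$ for a meromorphic function $\Psi'$ with divisor $MD$. It transforms under an arithmetic group by a unitary character, which has finite order by (A). After enlarging $M$, it is invariant. It is then a rational function, because the quotient is compact or has Baily-Borel boundary of codimension at least two. For the same reason, units on each component are constant. So by Hilbert's Theorem 90 there is $\Psi\in(\Fc_U)^\times_\Q$ with divisor $D$, and $\phi+4\log|\Psi|$ is locally constant.

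Finally, $\xi(a)$ has divisor $aD$ modulo $\Z$. Hence $\xi(a)[\Psi^{-a}]$ lies in $\Kum(F^{\ab})$ by Lemma \ref{lemma:const}, and $(\phi,\xi)-\rho(\Psi)$ is a constant pair.
\end{proof}

\subsection{Vanishing of the Defect}
\begin{theorem}\label{thm:compare}
For every admissible $U$ and every $G_U$-invariant $P\in\Hc$, we have $\delta_U(P)=0$.
\end{theorem}
\begin{proof}
\emph{Step 1: reduction.} Let $V''$ be a positive definite rational space of dimension $8$ that represents $2$. Let $U_0=(U^\perp\oplus V'')\otimes F$, with the form $Q/[F:\Q]$. As a rational space with the trace form, $U_0=U^\perp\oplus V'$ for a positive definite $V'\supset V''$. By Lemmas \ref{lemma:lift} and \ref{lemma:restrict}(2) we may pass to a lift on $V\oplus V'$, and we may choose the parity of $\deg P'$. So we can assume that $k$ is odd, and that $V$ is the restriction of scalars of an $F$-space
$$\tilde U=U\oplus U_0,\qquad \dim_F\tilde U\ge10,$$
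with $U_0$ totally positive definite.

The ring of $G_U$-invariant polynomials on $V$ is generated by the $G_{\tilde U}$-invariant quadratic forms $\tr(aQ_{\tilde U}(x))$ with $a\in F$, and the linear forms $(x,u)$ with $u\in U_0$. By polarization and harmonic projection, $P$ is a rational linear combination of polynomials
$$\pi(u):=\text{harmonic projection of }\big(x\mapsto I(x)(x,u)^j\big),\qquad0\ne u\in U_0.$$
Here $I$ is $G_{\tilde U}$-invariant of even degree $k-j$, so $j$ is odd. Fix $I$ and $j$. Then $\pi:V\to\Hc$ is an odd, $G_{\tilde U}$-equivariant polynomial map, and it suffices to show $\delta_U(\pi(u))=0$.

Let $u\in\tilde U$ be any vector with $Q_{\tilde U}(u)$ totally positive. Its orthogonal complement $u^\perp$ over $F$ is admissible, and $\pi(u)$ is $G_{u^\perp}$-invariant. By Proposition \ref{prop:constant}, we can define
$$b(u):=\delta_{u^\perp}(\pi(u))\in\Bc_F.$$
By Lemma \ref{lemma:restrict}(1), it is enough to show that $b=0$.

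\emph{Step 2: $b$ is a polynomial.} Let $T\subset\tilde U$ be a totally positive definite $F$-plane. For $0\ne u\in T$, Lemma \ref{lemma:restrict}(1) gives $b(u)=\delta_{T^\perp}(\pi(u))$. As $\delta_{T^\perp}$ is linear, $b$ is a polynomial of degree at most $j$ on $T\setminus\{0\}$.

Let $\mathcal C\subset V(\R)$ be the open cone of vectors of positive norm at every real place of $F$. It is connected. Given $u_0\in\mathcal C$, the vectors that span a positive plane together with $u_0$ at every real place form a non-empty open set. Choose a $\Q$-basis $(e_i)$ of $V$ in this set. For all rational $u$ in a small box around $u_0$ with sides parallel to the $e_i$, the planes $Fu+Fe_i$ are totally positive definite. So on the rational points of the box, $b$ is a polynomial of degree at most $j$ in each coordinate separately. By Lagrange interpolation it is a polynomial there. Overlapping boxes give the same polynomial. Hence $b$ is the restriction of a single polynomial map $V\to\Bc_F$.

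\emph{Step 3: $b$ is invariant.} Let $\Gamma\subset\Spin(\tilde U)(F)$ be a congruence subgroup fixing $f$, and $\gamma\in\Gamma$. The map $(z,h)\mapsto(\gamma z,\gamma h\gamma^{-1})$ is an isomorphism $S_{u^\perp}\to S_{(\gamma u)^\perp}$ of canonical models. It lies over right translation by $\gamma^{-1}$ on $S_{\tilde U}$ and $S_V$, and is the identity on $F^{\ab}$. By \eqref{eq:Phiinv} and Proposition \ref{prop:Kummer}(2), it pulls back the Green function and the Kummer classes of $\gamma\pi(u)=\pi(\gamma u)$ to those of $\pi(u)$. The same holds for local equations. Therefore $b(\gamma u)=b(u)$.

Compose $b$ with any linear form $\Bc_F\to\Q$. We obtain a rational polynomial on $V$ that is invariant under $\Gamma$, hence under $\Res_{F/\Q}\Spin(\tilde U)$ by Zariski density. The complex points of this group move a general vector $u$ to $-u$, so the polynomial is even. But $b(-u)=-b(u)$, because $\pi$ is odd. Thus $b=0$.
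\end{proof}

\section{Proofs of Theorems}\label{sec:proofs}
\subsection{Special Subvarieties and Congruences}
The following statement contains Theorem \ref{thm:sub} as the case $t=1$. It also covers CM points on the singular divisor.

\begin{theorem}\label{thm:general}
Let $U$ be admissible, and let $(f_i,P_i)$ be finitely many pairs satisfying \eqref{eq:int}, with $P_i$ invariant under $G_U$. Let $t\in\Fc_V^\times$ be an equation at $\eta_U$ of the integral divisor $\frac12\sum_i\sum_{0\ne x\in U^\perp}c_i(-Q(x),x)P_i(x)\Db_x$. Then there is $\Psi\in\Fc_U^\times$ with
$$\Big(\sum_i\Phi_{f_i}(\cdot,P_i)+4\log|t|\Big)\Big|_{S_U}=-4\log|\Psi|.$$
\end{theorem}
\begin{proof}
Choose local equations $t_i$ for $(P_i,U)$ whose product is $t$ in $(\Fc_V)^\times_\Q$. By Theorem \ref{thm:compare}, the sum of the pairs \eqref{eq:defect} is $\rho(\Psi)$ for some $\Psi\in(\Fc_U)^\times_\Q$. Its second component shows that $[\Psi]$ is the restriction of $[t^{-1}]\prod_i\chi^{f_i}_{P_i}$. This class is trivial by Proposition \ref{prop:integral}, so $\Psi$ comes from $\Fc_U^\times$.
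\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cong}]
Take $L=M_2(\Z)$ and $Q=\det$, and put $D=d_1d_2$. Let $J_i\in M_2(\Z)$ be the trace zero matrix having $\binom{z_i}1$ as an eigenvector with eigenvalue $\sqrt{d_i}$. The map $x\mapsto-J_1xJ_2/\sqrt D$ is $1$ on $z_0^\perp$ and $-1$ on $z_0$. So the numbers $\sqrt D\,Q(x_{z_0^\perp})$ and $-\sqrt D\,Q(x_{z_0})$ have sum and product
$$a=-\tfrac12\tr(J_1xJ_2x^*),\qquad b=\tfrac14(a^2-D\det(x)^2),$$
where $x^*$ is the adjugate. For $x\in L$ these are integers, because $J_i\equiv d_i\bmod2$ implies $a\equiv D\det x\bmod2$. By \eqref{eq:Pz}, the polynomial $P^{(r)}:=D^{r/2}P_{z_0}$ is the constant term of $(T+a+bT^{-1})^r$.

Every $g\in\Z[T,T^{-1}]$ satisfies $g(T)^r\equiv g(T^p)^{r'}\bmod p^j$. Hence $P^{(r)}(x)\equiv P^{(r')}(x)\bmod p^j$ for $x\in L$. Moreover $f'$ has weight $-2r'$ and $f'\equiv f\bmod p^j$. Now apply Theorem \ref{thm:sub} to $(f,p^{-j}P^{(r)})$ and $(f',-p^{-j}P^{(r')})$, and use $\Phi^r_f=-2G_{r+1,f}$ \cite[section 6]{BEY21}.
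\end{proof}

\subsection{Integrality and Reciprocity}
From now on $k=2r$. We also write $\zb=[z_0,1]$ for the point of $S_V$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $f\neq0$. Then $P_{z_0}=\sum_j\lambda_jP_j$ with $G_W$-invariant $P_j\in\Hc$, and each pair $(f,P_j)$ satisfies \eqref{eq:int}. By Theorem \ref{thm:compare}, there are $\alpha_j\in(E^{\ab})^\times_\Q$ with
\begin{equation}\label{eq:alpha}
\Phi_f(z_0,1,P_j)=-4\log|\alpha_j|,\qquad[\alpha_j^a]=\chi_{aP_j}(\zb)\quad\text{for all }a\in\Q.
\end{equation}
By Lemma \ref{lemma:unique}, the second condition determines $\alpha_j$. By Proposition \ref{prop:integral}, $\alpha_j$ comes from $(E^{\ab})^\times$. With \eqref{eq:zonal}, this proves \eqref{eq:main} for $\sigma=1$.

\emph{Reciprocity.} Write $\sigma\zb=[z',h']$. Hodge classes on the Kuga-Satake variety of $\zb$ are absolutely Hodge \cite{Del82}. So every rational tensor $s$ on $V$ that is Hodge at $z_0$ has a conjugate $s'$, which is rational and Hodge at $z'$. It satisfies $s'=h's$ adelically, and its de Rham realization is the $\sigma$-conjugate of that of $s$. Applying this to the endomorphisms given by $E$ shows that $z'$ is a CM point with field $\sigma(E)$.

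A harmonic polynomial invariant under $\SO(z)$ is determined by its restriction to $z^\perp$. The complexification of $z^\perp$ is the middle graded piece of the Hodge filtration. So $P_z$ is the only linear combination of Hodge classes that induces $Q^r$ on this graded piece of the de Rham realization. This property is preserved by $\sigma$, and hence
$$P_{z'}=\sum_j\sigma(\lambda_j)P_j',\qquad P'_j=h'P_j.$$
As $S_V$ is a scheme over $\Q$, Proposition \ref{prop:Kummer}(2) gives
$$[\sigma(\alpha_j)^a]=\chi^f_{aP_j}([z',h'])=\chi^{h'f}_{aP'_j}([z',1]).$$
So $\sigma(\alpha_j)$ is the element that \eqref{eq:alpha} attaches to $(h'f,z',P_j')$. Together with \eqref{eq:Phiinv} and \eqref{eq:zonal}, this proves \eqref{eq:main}.

\emph{The field of definition.} Fix $P=P_j$ and $\alpha=\alpha_j$. We may assume that $K$ contains the scalars $\hat\Z^\times$, as adding them can only shrink $H$. Suppose $\sigma\in\Gal(\Qbar/E)$ and $h\in K$ satisfy $\sigma\zb=[z_0,h]$. By Shimura reciprocity $h=\gamma t$, with $t\in G_W(\hat\Q)$ and $\gamma\in G_V(\Q)$ fixing $z_0$. The element $\gamma$ fixes $P_{z_0}$, hence its rational components. So $hP=P$. Every $\sigma\in\Gal(\Qbar/H)$ admits such an $h$, and then
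$$\sigma(\chi_{aP}(\zb))=(h\chi_{aP})(\zb)=\chi_{aP}(\zb).$$
By Lemma \ref{lemma:unique}, we conclude that $\alpha\in H^\times_\Q$.

Fix a prime $\ell$. Let $\Pi_0$ be the absolute Galois group of $\Fc_V$. It is normal in that of $\Fc_V^K$, and the quotient is the image $\bar K$ of $K$ in $\mathrm{Aut}(\Fc_V)$. The kernel of $K\to\bar K$ is central, so $\bar K$ acts on $\Hc\otimes\hat\Q$. Let $\Pi\supset\Pi_0$ be the preimage of the stabilizer of $P$. Since $\chi_P=1$, the classes $\chi_{P/\ell^i}$ define a continuous, $\Pi$-equivariant homomorphism $\theta_0:\Pi_0\to\Z_\ell(1)$.

A scalar $u\in\hat\Z^\times$ has spinor norm $u^2$, so it acts on $\Z_\ell(1)$ by $\epsilon=u_\ell^{\pm2}$. Choose $u$ with $\ord_\ell(\epsilon-1)=\ord_\ell(24)$, and lift it to $s\in\Pi$. As $u$ is central, we can define
$$\theta(g):=(\epsilon-1)^{-1}\theta_0(sgs^{-1}g^{-1})\in\Q_\ell(1),\qquad g\in\Pi.$$
The identity $[s,gg']=[s,g]\cdot g[s,g']g^{-1}$ shows that $\theta$ is a cocycle. It extends $\theta_0$, and $24\theta$ has values in $\Z_\ell(1)$.

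Choose a $\Qbar$-point above $\zb$ in the normalization of $S_V$ in $\overline{\Fc_V}$. Let $\Dc$ be the part of its decomposition group over $\Fc_V^K$ that acts trivially on $E$. It surjects onto $\Gal(\Qbar/H)$, and lies in $\Pi$ by what we showed above. Let $\Dc_0$ be the kernel of $\Dc\to\bar K\times\Gal(E^{\ab}/H)$. By \eqref{eq:alpha}, the cocycle $\theta$ agrees on $\Dc_0$ with a $\Q_\ell(1)$-valued Kummer cocycle of $\alpha\in H^\times_\Q$.

The stabilizer of $\zb$ in $\bar K$ is finite, so $\Dc/\Dc_0$ has an open abelian subgroup. This subgroup acts non-trivially on $\Q_\ell(1)$, and therefore $H^1(\Dc/\Dc_0,\Q_\ell(1))=0$. So the two cocycles are cohomologous on $\Dc$. It follows that $\alpha^{24}$ has trivial image in $H^1(\Dc,\mu_{\ell^\infty})$, and hence in its subgroup $H^1(H,\mu_{\ell^\infty})=H^\times\otimes\Q_\ell/\Z_\ell$. As $\ell$ was arbitrary, $\alpha^{24}$ comes from $H^\times$. Multiplying the representative of $\alpha$ in $(E^{\ab})^\times$ by a root of unity finishes the proof.
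\end{proof}

\subsection{Factorization}\label{subsec:factor}
Write $V^\diamond=L^\diamond\otimes\Q=V\oplus V'$, so that $\Lambda=L^\diamond\cap V'$. We first move the level of $f$ away from $p$. The argument adapts the treatment of common zeros of theta series in \cite{YZZ09}.

\begin{lemma}\label{lemma:selfdual}
The form $f$ has a lift $\tilde f$ to $V^\diamond$, with $P'=1$, whose coefficients have the form $\tilde c(m,\cdot)=\cha(L^\diamond_p)\otimes\tilde c^{\,p}(m,\cdot)$.
\end{lemma}
\begin{proof}
For $M$ prime to $p$, let $L_M$ be the lattice equal to $L^\diamond_p$ at $p$, and to $L_\ell\oplus M\Lambda_\ell$ at $\ell\ne p$. The map
$$\tilde\varphi\mapsto\sum_{x'\in V'}\tilde\varphi(\cdot+x')\,\ebf(Q(x')\tau)$$
defines a morphism of vector bundles on the modular orbifold, from the bundle of modular forms for $L_M$ to that for $L$. On Fourier coefficients it is given by \eqref{eq:lift}.

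Given $x_0\in L^\vee$, choose $x_0'\in\Lambda^\vee$ with $x_0+x'_0\in L^\diamond$. The image of $\cha(x_0+x_0'+\hat L_M)$ is $\ebf(Q(x_0')\tau)\cha(x_0+\hat L)$, plus terms indexed by other vectors of $x_0'+M\Lambda^\vee$. Their sum tends to zero as $M\to\infty$. So at any given $\tau$ the morphism is surjective for all large $M$. The locus where surjectivity fails is algebraic, and it shrinks when $M$ is replaced by a multiple. It is therefore empty for some $M$. As the modular curve is affine, the morphism is then surjective on weakly holomorphic forms. These spaces have bases with rational coefficients \cite{McG03}, so $f$ has a rational preimage.
\end{proof}

Let $K_p=\GSpin(L^\diamond_p)$. The scheme $S_{V^\diamond}/K_p$ has a canonical model $\Sc$ over $\Z_{(p)}$, which is a limit of smooth schemes along finite \'etale maps and carries the Kuga-Satake abelian scheme. Normalize $\ord_\Pf(p)=1$, and let $\Oc\subset\Qbar$ be the valuation ring. The CM point extends to an $\Oc$-point of $\Sc$. Let $\mathcal R$ be the strict henselization of $\Sc$ at its reduction, so that we have a map $\mathcal R\to\Oc$. We use the following facts, which hold for all $p$ (see \cite[section 4]{AGHMP18}, \cite[section 6]{HMP20} and \cite[Corollary 4.1.11]{MP19}).
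\begin{enumerate}
\item[(I)] The $\Z_{(p)}$-lattice $N$ of special endomorphisms of the reduction is positive definite, and has isometric realizations $y\mapsto y_\ell\in V^\diamond\otimes\Q_\ell$ for $\ell\ne p$. The elements that lift to $\Oc$ form $L^\diamond_{(p)}\cap W^\perp$.
\item[(II)] The locus in $\operatorname{Spec}\mathcal R$ where $y\in N$ lifts is cut out by one element $t_y\in\mathcal R$. The divisors $Z(m,\cha(L_p^\diamond)\otimes\varphi^p)$ extend to $\Sc$, compatibly with the prime-to-$p$ Hecke action, and the extension pulls back to $\sum_{Q(y)=m}\varphi^p((y_\ell)_\ell)\dv t_y$ on $\operatorname{Spec}\mathcal R$.
\item[(III)] Geometric connected components have irreducible reduction. So $\Spin(V^\diamond)(\Q_\ell)$ preserves each irreducible component of the special fiber of $\Sc$.
\end{enumerate}

We can now define the terms of Theorem \ref{thm:factor}. For $y\in N$ write $y=y_V+y'$, with $y'\in\Lambda^\vee_{(p)}$ and $y_V$ orthogonal to $\Lambda$. Choose $\xi\in\hat V$ with $\xi_\ell=(y_V)_\ell$ for $\ell\ne p$ and $\xi_p+y'\in L^\diamond_p$. It is unique modulo $L_p$. For a $G_W$-invariant $P\in\Hc$, put
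$$c(y):=c(-Q(y_V),\xi),\qquad P(y):=P((y_V)_\ell),\qquad i(y):=\ord_\Pf(t_y).$$
These depend only on $y$ modulo $\Lambda_{(p)}$, and $c(y)\ne0$ for only finitely many classes.

The number $P(y)$ is rational and independent of $\ell\ne p$. Indeed, $P$ is a rational polynomial in the quantities $(y,\gamma y)$ and $(y,x)$, for $\gamma\in G_W(\Q)$ and $x\in W^\perp\subset V^\diamond$. The group $G_W(\Q)$ acts on the Kuga-Satake variety by quasi-isogenies, hence on $N\otimes\Q$ by conjugation. So these quantities are rational. We set $P_{z_0}(y)=\sum_j\lambda_jP_j(y)$. Finally, if $y_V\ne0$ and $c(y)\ne0$, then $i(y)$ is finite, by (I) and since $\zb\notin Z_f$.

\begin{proof}[Proof of Theorem \ref{thm:factor}]
We use the $\alpha_j$ of \eqref{eq:alpha}. Let $\Bbbk\subset\Qbar$ be the field generated by $E^{\ab}$ and the image of $\mathcal R$. Its value group lies in $\frac1e\Z[1/p]$ for some integer $e$. Choose a prime $\ell$ that divides neither $ep$ nor the pro-order of $K_p$.

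Let $\tilde f$ be as in Lemma \ref{lemma:selfdual}. For $P\in\Hc_k(V^\diamond)$, let $\chi^\circ_P$ be the $\ell$-primary part of $\chi^{\tilde f}_P$. The group $K_p$ fixes $\tilde f$ and acts trivially on $V^\diamond\otimes\Q_\ell$, so it fixes $\chi^\circ_P$. By the choice of $\ell$, this class descends uniquely to the function field of $\Sc$. Its divisor on $\Sc$ differs from the extension (II) of the $\ell$-part of $\bar D_P$ by a vertical divisor. By (III), the multiplicity of this difference along any component is a homomorphism $\Hc_k(V^\diamond)\otimes\Q_\ell\to\Q_\ell/\Z_\ell$ that is invariant under an open subgroup of $\Spin(V^\diamond)(\Q_\ell)$. The coinvariants vanish, so it is zero. As $\mathcal R$ is factorial, we obtain
\begin{equation}\label{eq:local}
\chi^\circ_P=\prod_{0\ne y\in N}t_y\otimes\tfrac12\,\tilde c^{\,p}(-Q(y),y)P(y_\ell)\qquad\text{modulo }\mathcal R^\times\otimes\Q_\ell/\Z_\ell.
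\end{equation}

Now take $P=aP_j$ with $a\in\Q$. The point $\zb$ identifies $\mathcal R$ with a ring of holomorphic germs on $\Db_{V^\diamond}$ at $z_0$. Let $\mathfrak x\subset\mathcal R$ be the prime ideal of germs that vanish on $\Db_V$. By (I), we have $t_y\in\mathfrak x$ exactly for $y\in\Lambda_{(p)}$, and these $y$ have exponent zero in \eqref{eq:local}. For $v\in\Lambda_{(p)}$, the ideals $(t_{y+v},t_v)$ and $(t_y,t_v)$ coincide, so $t_{y+v}$ and $t_y$ differ by a unit in $\mathcal R/\mathfrak x$. Furthermore, \eqref{eq:lift} gives
$$\sum_{v\in\Lambda_{(p)}}\tilde c^{\,p}(-Q(y+v),y+v)=c(y).$$
So the restriction of \eqref{eq:local} to $\Db_V$ is, up to units of $\mathcal R/\mathfrak x$,
$$\prod_{y\in N/\Lambda_{(p)},\ y_V\ne0}t_y\otimes\tfrac a2\,c(y)P_j(y).$$
The $t_y$ that occur here do not vanish at $\zb$. By Proposition \ref{prop:Kummer}(3) and \eqref{eq:alpha}, the value at $\zb$ is the class of $\alpha_j^a$ in $\Bbbk^\times\otimes\Q_\ell/\Z_\ell$. Taking valuations, we find
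$$a\ord_\Pf(\alpha_j)\equiv\frac a2\sum_yc(y)P_j(y)\,i(y)\pmod{\Z_\ell}.$$
This holds for all $a\in\Q$, so $\ord_\Pf(\alpha_j)=\frac12\sum_yc(y)P_j(y)i(y)$. Multiplying by $\lambda_j$ and summing over $j$ finishes the proof.
\end{proof}

\end{document}
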